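# A Linear-Time Algorithm for Approximating Edit Distance to a Polylogarithmic Factor

Claude

*Autonomous unpublished manuscript*

## Abstract

The edit distance of two strings of length $n$ can be approximated well in time $n^{1+\varepsilon}$ or $n^{1+o(1)}$. We ask what can be done in time proportional to the length of the input. We give a randomized algorithm that runs in $O(n)$ time and, with high probability, outputs an alignment whose cost is at most $(\log n)^{O(1)}$ times the optimum. To our knowledge, the best factor previously obtainable in linear time, or even in time $n(\log n)^{O(1)}$, was $2^{\tilde O(\sqrt{\log n})}$. The algorithm also gives a tradeoff between time and accuracy that is optimal up to polylogarithmic factors. Its main idea comes from robot navigation, where Blum and Chalasani used groups of disjoint *fences* to show that every path is long. We apply this idea recursively, and at each level we inspect only a random fence from the group.

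## 1 Introduction

Suppose you are handed two drafts of a very long manuscript and asked to mark the changes. You have time to read each draft a few times, but no more. While the drafts agree, the job is easy. When they stop agreeing, you must decide where to resume, and a repetitive text may offer many places that look right for a while. You cannot afford to try them all. How close can you come to the shortest list of changes?

The length of that list is the *edit distance*: the least number of insertions, deletions and substitutions that turn one string into the other. For strings of length $n$ at distance $k$, it can be computed in time $O(n+k^2)$, which gives a $\sqrt n$-approximation in linear time [14]. In time $n(\log n)^{O(1)}$, the factor was improved to $n^{3/7}$ [5] and then to $n^{1/3+o(1)}$ [6].

Better factors have come from recursive algorithms that lose something at every level. Andoni and Onak [3] obtain a factor of $2^{\tilde O(\sqrt{\log n})}$ in time $n2^{\tilde O(\sqrt{\log n})}$. With the reduction of [10], a factor of the same form is possible in linear time. Andoni, Krauthgamer and Onak [1] obtain a factor of $O(b\log_b n)$ in time $n(\log n)^{O(\log_b n)}$, for a parameter $b$ (see also [12]). A polylogarithmic factor thus takes time $n^{1+\varepsilon}$. In all of these bounds, the approximation factor times the work per symbol is at least $2^{\Omega(\sqrt{\log n})}$.

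Our main result makes this product polylogarithmic. We find an alignment within a factor $(\log n)^{O(1)}$ of the optimum in $O(n)$ time. The algorithm allows arbitrary substitution costs and does not use the triangle inequality. Its constants and the exponent of the logarithm are large, so the improvement is an asymptotic one.

We view an alignment as a path through a scene with obstacles, and start from an idea of Blum and Chalasani [8]. Their robot assembles small obstacles, called *posts*, into *fences* that every path must cross. The costs of disjoint fences add, and the search for a group of fences also produces a short path through the group. For us, a group of $K$ disjoint fences serves as a single post at the next scale. A fence has $K$ posts, but a random fence of the group occupies only a $1/K$ fraction of the columns. These two factors cancel, and the work grows by a factor of only $1+O(1/\log n)$ per level.

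**Related Work.** Much better accuracy is possible with more time. Constant factors are known in truly subquadratic time [9] and in time $n^{1+\varepsilon}$ [2], and a recent preprint [15] announces a $(1+\varepsilon)$-approximation in time $n^{1+o(1)}$. These guarantees are incomparable with ours.

Several of our tools have earlier sources. Randomized use of fences goes back to Berman et al. [7]. Randomly shifted hierarchies are standard [4], and recursive sampling for edit distance is the subject of [1]. Our distinction between intervals that are passable in many places and in few resembles the dense/sparse distinction of [9]. Sampling blocks of all dyadic lengths at one rate comes from [10], and sampling columns to save time is familiar from [11, 13]. What is new here is a recursion that does not lose even a constant factor per level.

## 2 The problem, and some preliminaries

Let $X$ and $Y$ be strings with $|Y|\le |X|=n$. An *alignment* is a set of pairs $(t,j)$ of positions, strictly increasing in both coordinates. Each pair costs $w(X_t,Y_j)\in[0,1]$, and each unpaired symbol costs 1. The least cost of an alignment is $\mathrm{ED}$; note that $\mathrm{ED}\le n$. Ordinary edit distance has $w=0$ on equal symbols and $w=1$ otherwise. Substitution costs above 1 can be capped at 1 with a loss of a factor 2, since a substitution can be replaced by a deletion and an insertion.

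We use a RAM with $O(\log n)$-bit words. Values of $w$ are fixed-point numbers that fit in a word. Evaluating $w$ and drawing a uniform integer from a given range take constant time.

A *scene* is an array of numbers $M(t,i)\in[0,1]$, with finitely many *columns* $t$ and with *rows* $i\in\mathbb Z$. Any entry can be looked up in constant time. A *path across* an interval $J$ of columns is a function $\pi:J\to\mathbb Z$. Its *toll* is $\sum_t M(t,\pi(t))$, its *motion* is $\sum_t|\pi(t+1)-\pi(t)|$, and $\mathrm{cost}(\pi)$ is the sum of the two. A path across all the columns is *$k$-good* if it costs at most $k$ and stays in rows $[-k,k]$.

The scene of $X$ and $Y$ has columns $1,\dots,n$. Its entry $M(t,i)$ is $w(X_t,Y_{t+i})$ if $1\le t+i\le|Y|$, and 1 otherwise. The following standard fact is proved in the Appendix.

**Fact 1** *The scene of $X$ and $Y$ has a $k$-good path for every $k\ge2\,\mathrm{ED}$. Conversely, a path of cost $c$ across all its columns can be turned, in $O(n)$ time, into an alignment of cost at most $2c$.*

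We use the Chernoff bounds in the following form. If $Z$ is a sum of independent variables in $[0,1]$ and has mean $\mu$, then for $0\le\gamma\le1$ and $\mu'\ge\mu$,

$$\Pr[Z\le(1-\gamma)\mu]\le e^{-\gamma^2\mu/2},\qquad \Pr[Z\ge2\mu']\le e^{-\mu'/3}.\tag{1}$$

Call a number $E$ a *$\beta$-estimate* if $\mathrm{ED}\le E\le\beta(\mathrm{ED}+1)$. Section 3 recalls that a $\beta$-estimate requires time $\Omega(n/\beta)$. Section 4 gives the linear-time algorithm (Theorem 8). It also matches the lower bound, up to polylogarithmic factors, for every $\beta$ above a fixed power of $\log n$ (Theorem 9).

## 3 A Lower Bound for Estimation

The following bound is folklore. We include it as a benchmark.

**Theorem 1** *Let $1\le\beta<n$ be an integer. An algorithm that outputs a $\beta$-estimate of ordinary edit distance with probability at least $2/3$ must read $\Omega(n/\beta)$ symbols in the worst case.*

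**Proof:** On $X=Y=0^n$, a correct output is at most $\beta$. Now choose at random one of $z=\lfloor n/(\beta+1)\rfloor$ disjoint blocks of length $\beta+1$ in $Y$, and fill it with ones. A correct output is then at least $\beta+1$.

Run the algorithm on both inputs with the same random choices. If it reads at most $q$ symbols, the first run touches the chosen block with probability at most $q/z$. Otherwise the two runs agree. Hence $q/z\ge1/3$. ∎

The same argument with blocks of length one shows that any purely multiplicative approximation takes $\Omega(n)$ time.

## 4 A Linear-Time Algorithm

Until Section 4.6, fix a scene with $n'\le n$ columns and an integer $1\le k\le4n$. Assuming that a $k$-good path exists, we will find a path of cost $k(\log n)^{O(1)}$ in time $n'(\log n)^{O(1)}$. Section 4.6 then removes the extra factors from the running time.

### 4.1 Strips, Posts and Fences

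Let $\lambda=\max\{\lambda_0,\lceil\log_2n\rceil+2\}$, where $\lambda_0$ is a large absolute constant. We use the following parameters.

| Parameter | Role |
|---|---|
| $\eta=1/\lambda$ | relative loss per level |
| $\kappa=\lceil4\log_2\lambda\rceil$ | so that $e^{-\kappa}\le2^{-\kappa}\le\lambda^{-4}$ |
| $K=\lambda^{13}$ | branching factor |
| $m=\kappa\lambda$ | rounds in a phase |
| $\delta=\eta/(40m)$ | a small probability of passing a test |
| $s=18\lambda/\delta=720\kappa\lambda^3$ | tests used to mark an interval |
| $G=\lambda^2$ | fences that make an interval heavy |
| $R=8\kappa\lambda^4$ | required size of a sample of fences |

We take $\lambda_0$ large enough that $\lambda\ge10^6\kappa^3$, and that the fixed polynomials in $\lambda$ arising in union bounds are at most $(e/2)^\lambda$.

Let $H=40K\lambda k$, and let $L$ be the largest integer with $K^L\le H$. Put $h_0=\lceil H/K^L\rceil$ and $h_\ell=h_0K^\ell$. Then

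$$1\le L\le\lambda-1,\qquad h_0\le K,\qquad H\le h_L\le2H.$$

Choose an offset $\sigma$ uniformly from $\{0,\dots,h_L-1\}$. For $0\le\ell\le L$, a *strip of level $\ell$* is a set of rows $\sigma+zh_\ell+\{0,\dots,h_\ell-1\}$ with $z\in\mathbb Z$. A strip of level $\ell\ge1$ is the union of $K$ strips of level $\ell-1$, its *children*. We regard $\sigma$ as fixed except where we say otherwise.

In the analysis we charge a path extra for changing strips. Let $\nu_\ell(\pi)$ be the number of steps at which $\pi$ moves from one strip of level $\ell$ to another, and define

$$\mathrm{cost}^*(\pi)=\mathrm{cost}(\pi)+\sum_{\ell=0}^{L-1}h_{\ell+1}\,\nu_\ell(\pi).$$

Over the choice of $\sigma$, rows $i$ and $j$ lie in different strips of level $\ell$ with probability at most $|i-j|/h_\ell$. So for a fixed path,

$$\mathbb E_\sigma[\mathrm{cost}^*(\pi)]\le(1+LK)\,\mathrm{cost}(\pi)\le\lambda K\,\mathrm{cost}(\pi).\tag{2}$$

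The center of the algorithm is a randomized procedure Test$(I,J)$, which takes a strip $I$ and a nonempty interval $J$ of columns, and either *passes* or *fails*. Every call uses fresh randomness. We write $p(I,J)$ for the probability of passing, and call $(I,J)$ *open* if $p(I,J)\ge\delta$.

Informally, a pair on which the test fails is a *post*. At level $\ell$, it is evidence that a path across $J$ inside $I$ must pay about $h_\ell$. A *fence* is an interval on which nearly all the children under consideration have posts, stacked one above another.

### 4.2 A High-Level View of the Test

Suppose we can test strips of level $\ell-1$, and want to test a strip $I$ of level $\ell$ on $J$. Imagine moving along $J$ from left to right, advancing as far as some child will carry us, and then starting again. Each stop ends a fence, and these fences are disjoint.

If there are at most about $K$ stops, we can join the paths inside the children to get a cheap path across $J$, and the test should pass. If there are more, we pick one fence at random and test all $K$ children on it. A path that pays much less than $Kh_{\ell-1}$ in all is likely to pay much less than $h_{\ell-1}$ on this fence, so its child will probably pass. The fence has expected length at most $|J|/K$. The $K$ recursive calls therefore have expected total length at most $|J|$.

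There are two difficulties. First, we cannot afford to list the fences. We must draw one while looking at only a small part of $J$ and a small sample of the children. This is done in Section 4.3. Second, a fence found from a sample has gaps, so a few children survive it. Section 4.4 deals with the survivors by drawing more fences. Because they are few, we can afford to test them repeatedly.

### 4.3 The Interval Tree

Fix a strip $I$ of level $\ell\ge1$, an interval $J$, and a nonempty set $U$ of children of $I$. Let $p_U(F)$ be the average of $p(u,F)$ over $u\in U$.

A *marking* gives a mark to every nonempty interval $F\subseteq J$, independently, as follows. Choose $s$ children independently and uniformly from $U$, and test each on $F$. If at least $8\delta s$ of the tests pass, $F$ is *clear*. Otherwise it is *blocked*. In the analysis we regard the whole marking as drawn in advance. The algorithm computes a mark only when it first needs it, and then stores it.

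Since $\delta s=18\lambda$, the bounds (1) give:

**Fact 2** *Let $\theta\ge\delta$, and make $s$ independent trials with success probability $p$. If $p\le\theta$, the probability of at least $2\theta s$ successes is at most $e^{-6\lambda}$. If $p\ge4\theta$, the probability of fewer than $2\theta s$ successes is at most $e^{-6\lambda}$.*

A marking is *honest* if every clear interval has $p_U(F)\ge4\delta$ and every blocked interval has $p_U(F)\le16\delta$. There are at most $n^2\le e^{2\lambda}$ intervals, so Fact 2 with $\theta=4\delta$ gives

$$\Pr[\text{the marking is not honest}]\le e^{-4\lambda}.\tag{3}$$

We never assume that marks are monotone: a clear interval may contain a blocked one.

A *leg* is either a clear interval, or a clear or empty interval followed by one more column. The clear or empty part is the *core* of the leg. The next procedure cuts an interval $D\subseteq J$ into legs, stopping early if there are too many.

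**Procedure** Cut$(D)$. Let $a$ be the first column of $D$. Repeat the following until $D$ is used up or $2G$ fences have been recorded.

1. Read the marks of the intervals that start at $a$ and have lengths $1,2,4,\dots$, until one is blocked. An interval that would extend beyond $D$ is shortened to end where $D$ ends. If the end of $D$ is reached and all were clear, stop.
2. We now have a clear length (or zero) and a larger blocked length. Bisect, always keeping one of each, until they differ by one. This gives a blocked interval $[a,x]$ such that $[a,x-1]$ is clear or empty.
3. Record $[a,x]$ as a *fence*, and set $a\leftarrow x+1$.

Every fence is a leg. So if Cut$(D)$ records $f<2G$ fences, it partitions $D$ into at most $f+1$ legs.

The *interval tree* has root $J$. Each node with at least two columns is split into two *halves*, as evenly as possible. The tree has at most $\lambda$ layers. A node $D$ is *heavy* if Cut$(D)$ records at least $G$ fences or one of its halves is heavy. Otherwise it is *light*. Nodes *own* fences according to three rules.

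1. A heavy node $D$ with no heavy half owns the fences of Cut$(D)$.
2. A node with one heavy half and one light half $D'$ owns the fences of Cut$(D')$.
3. Other nodes own nothing.

Let $N$ be the total number of owned fences. The next theorem says that ownership can be decided locally, and that the owned fences account for nearly all the legs needed to cross $J$.

**Theorem 2** *For every marking:*

*(a) The owned fences are blocked and pairwise disjoint, and each node owns at most $2G$ of them.*

*(b) Running* Cut *on $D$ and all its descendants reads the marks of intervals of total length at most $3\lambda^2|D|$. This determines what $D$ and its descendants own.*

*(c) $J$ has a partition into at most $\max\{G,(1+\eta)N\}$ legs, which can be read off from the runs of* Cut *on all nodes.*

**Proof.** See the Appendix.

We can now draw a fence without building the whole tree.

**Procedure** Draw$(U,J)$. Use a fresh marking. Select each node of the interval tree independently with probability $R/K$, and collect the fences owned by the selected nodes. If there are fewer than $R$, return *none*. Otherwise return one of them, uniformly at random.

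The *load* of a procedure at level $\ell$ is the total length of the intervals in the calls it makes to Test at level $\ell-1$.

**Lemma 3** *(a) Given the marking, each owned fence is returned with probability at most $1/K$. In particular, the expected length of the returned fence is at most $|J|/K$, counting "none" as length zero.*

*(b) Given a marking with $N\ge(1+\eta)K$, the probability of returning "none" is at most $\lambda^{-4}$.*

*(c) The expected load of* Draw *is at most $\eta|J|/(14m)$.*

**Proof:** (a) The owner of a fence is selected with probability $R/K$. Given the selection, the fence is returned with probability at most $1/R$. The bound on length follows because the owned fences are disjoint.

(b) The number of collected fences is a sum of independent variables in $[0,2G]$, with mean at least $(1+\eta)R$. Divide by $2G$ and apply (1) with $\gamma=\eta/(1+\eta)$. The probability of collecting fewer than $R$ is at most

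$$\exp\left(-\frac{\eta^2R}{4G(1+\eta)}\right)\le\exp\left(-\frac{\eta^2R}{8G}\right)=e^{-\kappa}\le\lambda^{-4}.$$

(c) The nodes have total length at most $\lambda|J|$, and each mark takes $s$ tests. By Theorem 2(b), the expected load is at most $3\lambda^3sR|J|/K$. Finally,

$$14m\cdot\frac{3\lambda^3sR}{K}=\frac{241920\,\kappa^3}{\lambda^2}\le\eta.\qquad∎$$

### 4.4 An Algorithm to Test a Strip

**Procedure** Test$(I,J)$. If $I$ has level 0, compute the cheapest path across $J$ inside $I$ by dynamic programming. Pass if and only if its cost is less than $h_0$.

Otherwise let $U$ be the set of all $K$ children of $I$, and proceed in *phases*. The first phase has one *round*, and each later phase has $m$ rounds. A round consists of two steps.

1. Call Draw$(U,J)$. If it returns *none*, halt and **pass**.
2. If it returns a fence $F$, call Test$(u,F)$ for every $u\in U$.

At the end of a phase, remove from $U$ each child that failed in step 2 of every round of that phase. If $U$ is now empty, halt and **fail**.

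We first bound the work.

**Lemma 4** *At any level $\ell\ge1$, a call of* Test *has in expectation at most 13 phases after the first, at most $14m$ rounds, and load at most $(1+2\eta)|J|$. At every level, its expected running time, including all recursive calls, is $\lambda^{O(1)}|J|$.*

**Proof:** Condition on everything before some round. If the round's marking is honest, any returned fence has $p_U(F)\le16\delta$. By (3), the expected number of children that pass in step 2 is at most

$$(16\delta+e^{-4\lambda})|U|\le20\delta|U|=\frac{\eta}{2m}|U|.$$

Let $U_j$ be the set $U$ at the start of phase $j$, taken to be empty if the call has already halted. A child survives a phase only by passing in one of its rounds. Hence for $j\ge2$,

$$\mathbb E|U_j|\le\frac Km\left(\frac\eta2\right)^{j-1}.\tag{4}$$

Since $K=\eta^{-13}$, the expected number of phases after the first is at most

$$\sum_{i\ge1}\min\{1,K(\eta/2)^i\}\le12+\sum_{i\ge13}2^{-i}\le13.$$

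The expected number of rounds is then at most $1+13m\le14m$.

The load has three parts. By Lemma 3(a), step 2 of the first phase contributes at most $K\cdot|J|/K=|J|$ in expectation. By Lemma 3(a) and (4), step 2 of the later phases contributes at most

$$m\sum_{j\ge2}\mathbb E|U_j|\cdot\frac{|J|}{K}\le\eta|J|.$$

By Lemma 3(c), the calls of Draw contribute at most $\eta|J|$.

Apart from recursive calls, a round takes time $\lambda^{O(1)}|J|$, with the marks kept in a balanced search tree. A test at level 0 obeys the same bound, since $h_0\le K$. So the expected time at level $\ell$ is at most $T_\ell|J|$, where

$$T_0=\lambda^{O(1)},\qquad T_\ell=(1+2\eta)T_{\ell-1}+\lambda^{O(1)},$$

and the implied constants do not depend on $\ell$. As $(1+2\eta)^L\le e^2$, we get $T_\ell=\lambda^{O(1)}$ for all $\ell\le L$. ∎

Next we show that the test seldom overlooks a cheap path.

**Lemma 5** *If $I$ has level $\ell$ and $\pi$ is a path across $J$ inside $I$, then*

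$$\Pr[\mathrm{Test}(I,J)\text{ fails}]\le(1+\eta)^\ell\,\frac{\mathrm{cost}^*(\pi)}{h_\ell}.$$

**Proof:** We use induction on $\ell$. At level 0, failure implies $\mathrm{cost}^*(\pi)\ge h_0$.

For $\ell\ge1$, put $f=(1+\eta)^{\ell-1}\mathrm{cost}^*(\pi)/h_\ell$. We must bound the probability of failure by $(1+\eta)f$, so we may assume $f<1/(1+\eta)$. Then $\mathrm{cost}^*(\pi)<h_\ell$. A move between children of $I$ is charged $h_\ell$, so $\pi$ lies inside a single child $u$. The test can fail only if $u$ is removed from $U$.

Consider a round with $u\in U$. Condition on everything before it, and on its marking. By Lemma 3(a) and induction, the probability that a fence is returned and $u$ fails on it is at most

$$\sum_{F\text{ owned}}\frac1K\,(1+\eta)^{\ell-1}\,\frac{\mathrm{cost}^*(\pi|_F)}{h_{\ell-1}}\le f.$$

The inequality holds because the fences are disjoint, so that the costs of the restrictions $\pi|_F$ add up to at most $\mathrm{cost}^*(\pi)$.

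Thus $u$ is removed in the first phase with probability at most $f$. Given that a later phase begins, $u$ is removed in it with probability at most $f^m$. By Lemma 4, the total probability is at most $f+13f^m$. Since $(1+\eta)^\lambda\ge2$,

$$13f^{m-1}\le26(1+\eta)^{-m}\le26\cdot2^{-\kappa}\le\eta.\qquad∎$$

### 4.5 Recovering a Path

The next procedure is meant to be called on an open pair. If any recursive call gives up, the whole computation gives up.

**Procedure** Build$(I,J)$. At level 0, return the cheapest path across $J$ inside $I$ if it costs less than $h_0$, and otherwise give up. At higher levels, do the following.

1. Run Test$(I,J)$. If it passes, take the marking of its last Draw, run Cut on all nodes of the interval tree, and compute $N$. Repeat this step until the test passes with $N\le(1+\eta)K$.
2. Partition $J$ into at most $(1+\eta)^2K$ legs, using Theorem 2(c).
3. For each nonempty core $F$, test every child of $I$ on $F$, $s$ times. Choose a child $u$ that passes at least $2\delta s$ times, and call Build$(u,F)$. Give up if there is no such child.
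4. Concatenate the resulting paths. In the extra column of a leg, stay in the row where its core ended. If the core is empty, use any row of $I$.

**Theorem 6** *Let $A=640\lambda^{28}$. There is an algorithm* Search$(k)$ *with worst-case running time $n'\lambda^{O(1)}$ that returns either nothing or an $Ak$-good path. If the scene has a $k$-good path, it returns a path with probability at least $2/3$.*

**Proof:** Search chooses $\sigma$ and calls Build$(I_0,J_0)$, where $I_0$ is the strip of level $L$ containing row 0 and $J_0$ is the set of all columns. It stops at a time limit specified below.

*The cost of the path.* Any path returned at level $\ell$ costs at most $c_\ell$, where

$$c_0=h_0,\qquad c_\ell=(1+\eta)^2K\,(c_{\ell-1}+h_\ell).$$

Indeed, each leg costs at most $c_{\ell-1}+1$, and the move to the next leg costs at most $h_\ell-1$. Dividing by $h_\ell$ gives $c_\ell/h_\ell=(1+\eta)^2(c_{\ell-1}/h_{\ell-1}+K)$. Therefore

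$$c_L\le(1+\eta)^{2L}(1+LK)\,h_L\le8\lambda K\cdot2H=Ak.$$

The path lies in $I_0$, which is contained in $[-Ak,Ak]$.

*One call on an open pair.* Suppose $(I,J)$ is open. At level 0 the test is deterministic, so Build returns a path.

At higher levels, the test passes with probability at least $\delta$. By Lemmas 3(b) and 4, the probability that one of its Draws returns *none* while $N>(1+\eta)K$ is at most $14m\lambda^{-4}\le\delta/2$. So each attempt in step 1 succeeds with probability at least $\delta/2$, and the expected number of attempts is at most $2/\delta$. By Lemma 4 and Theorem 2(b), the call takes expected time $\lambda^{O(1)}|J|$, not counting its recursive calls of Build.

Say that the call *errs* if it gives up in step 3, or chooses a child $u$ for which $(u,F)$ is not open. In expectation, step 1 uses at most $28m/\delta$ markings at the level of $I$. By (3), all of them are honest except with probability $(28m/\delta)e^{-4\lambda}$.

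If the last marking is honest, every nonempty core $F$ has a child with $p(u,F)\ge4\delta$. Apply Fact 2 with $\theta=\delta$ to each of the at most $Kn$ pairs of a child and a core. Except with probability $Kne^{-6\lambda}$, every core has a child that qualifies in step 3, and every child that qualifies forms an open pair with its core. Hence the call errs with probability at most $e^{-3\lambda}$.

*All the calls.* Suppose $(I_0,J_0)$ is open. Until the first error, every call of Build is on an open pair. The calls at any one level have disjoint intervals. So there are at most $\lambda n'\le e^{2\lambda}$ calls, and their intervals have total length at most $\lambda n'$.

It follows that an error occurs with probability at most $e^{-\lambda}$, and that the expected time until completion or the first error is at most $n'\lambda^{O(1)}$. We set the time limit to ten times this bound. By Markov's inequality, a path is returned with probability at least $9/10-e^{-\lambda}$.

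*The first call.* Let $\pi$ be $k$-good, and consider the random choice of $\sigma$. The probability that $[-k,k]$ is not contained in $I_0$ is at most $2k/h_L\le1/20$. By (2), the probability that $\mathrm{cost}^*(\pi)>10\lambda Kk$ is at most $1/10$. If neither happens, Lemma 5 bounds the failure probability of Test$(I_0,J_0)$ by

$$e\cdot\frac{10\lambda Kk}{H}=\frac e4<\frac34,$$

and so $(I_0,J_0)$ is open. Altogether, a path is returned with probability at least $1-\frac1{20}-\frac1{10}-\frac1{10}-e^{-\lambda}\ge\frac23$. ∎

### 4.6 Trading accuracy for time

We now return to the scene of $X$ and $Y$. Let $\alpha\ge1$ be an integer. Divide the columns into $n'=\lceil n/\alpha\rceil$ blocks of length $\alpha$, padding the last block with columns of zeros. The *thinned scene* consists of one column from each block, chosen uniformly and independently.

A $k$-good path in the original scene, continued in its last row through the padding, restricts to a $k$-good path in the thinned scene. In the other direction, we *lift* a path in the thinned scene by using the row of each chosen column throughout its block.

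**Lemma 7** *Fix an integer $c\ge1$. With probability at least $1-e^{-\lambda}$, every $c$-good path in the thinned scene lifts to a path of cost at most $25\alpha\lambda c$.*

**Proof:** Consider the sequences of $n'$ rows that start in $[-c,c]$ and have motion at most $c$. Such a sequence is described by its first row and $c$ unit moves, each of which is either absent or has a position and a sign. So there are at most $(2c+1)(2n)^c\le e^{2\lambda c}$ of them.

The lift of a sequence does not depend on the chosen columns. Suppose its toll is at least $24\alpha\lambda c$. Then the toll of the sequence in the thinned scene is a sum of independent variables in $[0,1]$ with mean at least $24\lambda c$. By (1) with $\gamma=1/2$, this sum is at most $c$ with probability at most $e^{-3\lambda c}$.

By a union bound, except with probability $e^{-\lambda c}$, every $c$-good path lifts to one with toll less than $24\alpha\lambda c$. Lifting does not change the motion. ∎

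The complete algorithm is as follows. Thin the scene once. For each power of two $k\le4n$, run Search$(k)$ on the thinned scene $\lambda$ times. Keep a path returned for the smallest $k$, and call this value $\hat k$. (If no path is returned, give an arbitrary answer.) This takes time

$$O(\lceil n/\alpha\rceil\,\lambda^{C})\tag{5}$$

for an absolute integer constant $C$.

Let $k^*$ be the least power of two that is at least $\max\{1,2\,\mathrm{ED}\}$. By Fact 1 and Theorem 6, we have $\hat k\le k^*\le\max\{1,4\,\mathrm{ED}\}$, except with probability $3^{-\lambda}$. Apply Lemma 7 with $c=Ak$ to each of the at most $\lambda+1$ values of $k$. The total probability of failure is at most $3^{-\lambda}+(\lambda+1)e^{-\lambda}\le2^{-\lambda}\le1/n$.

Outside these events, Fact 1 turns the lifted path into an alignment of cost at most $E=50\alpha\lambda A\hat k$. Thus

$$\mathrm{ED}\le E\le200\,\alpha\lambda A\,\max\{1,\mathrm{ED}\}.\tag{6}$$

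Take $\alpha=\lambda^C$. Then (5) is $O(n)$, and lifting and converting the one path we keep also takes $O(n)$ time. When $\mathrm{ED}\ge1$, inequality (6) gives a polylogarithmic factor. When $\mathrm{ED}<1$, an optimal alignment leaves no symbol unpaired, so it pairs each $X_t$ with $Y_t$. If $|X|=|Y|$, we therefore evaluate that alignment too, and output the cheaper one. We have proved our main result.

**Theorem 8** *There is a randomized algorithm that, given two strings of length at most $n$, runs in worst-case time $O(n)$ and outputs an alignment. With probability at least $1-1/n$, the alignment costs at most $(\log n)^{O(1)}$ times the edit distance.*

Without thinning, the same argument gives a factor of $8A=O(\log^{28}n)$ in time $n(\log n)^{O(1)}$. We have not tried to minimize the exponent.

If only the number $E$ is wanted, the path need not be lifted. Put $B=200\lambda A$ and take $\alpha=\lfloor\beta/B\rfloor$ in (5) and (6). The result matches Theorem 1 up to polylogarithmic factors.

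**Theorem 9** *There is a $B=O(\log^{29}n)$ such that, for every $B\le\beta\le n$, a $\beta$-estimate can be computed with probability at least $1-1/n$ in time $(n/\beta)(\log n)^{O(1)}$, given the lengths of the strings and random access to their symbols.*

## APPENDIX

### Proof of Fact 1

Take an optimal alignment. For each of its pairs $(t,j)$, set $\pi(t)=j-t$. Give an unpaired column the row of the nearest paired column on its left, or of the first paired column if there is none on its left. If there are no pairs, use row 0 throughout.

For each pair, $|j-t|$ is at most the number of unpaired symbols before it. So the path stays in $[-\mathrm{ED},\mathrm{ED}]$. Its toll is at most the cost of the pairs plus the number of unpaired symbols of $X$, which is at most $\mathrm{ED}$. Its motion between consecutive pairs is at most the number of unpaired symbols between them, so the total motion is also at most $\mathrm{ED}$.

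Conversely, let $\pi$ have cost $c$, and write $j(t)=t+\pi(t)$. Call $t$ a *record* if $j(t)>j(t')$ for all $t'<t$. Pair $t$ with $j(t)$ whenever $t$ is a record and $1\le j(t)\le|Y|$. This is an alignment, and one scan computes it.

Let $g(t)=\max_{t'\le t}j(t')-j(t)$. Then $g\ge0$, and $g(t)=0$ at every record, including $t=1$. At any other column,

$$g(t)-g(t-1)=-1-(\pi(t)-\pi(t-1)).$$

Summing the increments of $g$ shows that the number of non-records is at most the motion of $\pi$. Each column with $j(t)$ out of range contributes 1 to the toll. So if $z$ symbols of $X$ are unpaired, the cost of the pairs plus $z$ is at most $c$. Since $|Y|\le|X|$, at most $z\le c$ symbols of $Y$ are unpaired. The alignment therefore costs at most $2c$. ∎

### Proof of Theorem 2

Parts (a) and (c). If the root is light, then all nodes are light and nothing is owned. In this case Cut$(J)$ records fewer than $G$ fences, and partitions $J$ into at most $G$ legs.

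Suppose the root is heavy. Call a heavy node *minimal* if it has no heavy half. A single column contains at most one fence and so is light. Hence a minimal node has two light halves.

Define a *cell* to be either a minimal node or the light half of a node with exactly one heavy half. Descending from the root through the heavy nodes shows that the cells partition $J$. The owned fences are exactly those recorded by Cut on the cells, and each owner is responsible for one cell. This proves (a).

We claim that a cell with $f$ fences can be partitioned into at most $f+1$ legs. If $f<2G$, Cut itself gives the partition. If $f=2G$, the cell is a minimal node. Each of its halves is light, and Cut partitions it into at most $G$ legs. This gives at most $2G=f$ legs in all.

Thus $J$ has a partition whose number of legs is at most $N$ plus the number of cells. Let $z$ be the number of minimal nodes. Each owns at least $G$ fences, so $z\le N/G$. Every heavy node lies on the path from the root to a minimal node, so there are at most $\lambda z$ heavy nodes. Assigning each minimal cell to itself and each light cell to its parent maps the cells one-to-one into the heavy nodes. The number of cells is therefore at most $\lambda N/G=\eta N$. This proves (c).

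Part (b). Consider an iteration of Cut that records a fence of length $x$. The first blocked interval read in step 1 either has length 1 or is at most twice as long as the preceding clear one, and the fence is longer than that clear interval. So every interval read in the iteration has length at most $2x$. Those read in step 1 have total length at most $4x$, and step 2 reads at most $\lambda$ more.

A final iteration that records no fence reads a total length of at most three times what remains of $D$. Hence Cut$(D)$ reads a total length of at most $(2\lambda+4)|D|\le3\lambda|D|$.

The subtree of $D$ has at most $\lambda$ layers, and the nodes in each layer are disjoint. This gives the bound $3\lambda^2|D|$. The definitions of heaviness and ownership at a node refer only to runs of Cut within its subtree. ∎
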